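\RequirePackage{fix-cm}
\RequirePackage{amsmath}
\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amssymb}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\gs}{\Psi_{\rm gs}}
\begin{document}

\title{Equation of state of dilute one-dimensional soft bosons beyond the hard-rod model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Soft bosons beyond the hard-rod model}
\institute{}
\maketitle

\begin{abstract}
We determine the ground-state energy of dilute one-dimensional bosons with a soft repulsive
potential through fourth order in the density $n$, relative to the Tonks-Girardeau value.
Matching upper and lower bounds leave a relative error $O(n^5\log^2 n)$, uniformly in the
thermodynamic limit. The hard-rod equation of state is exact through second order. It is
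corrected at third order by a two-body effective volume, and at fourth order also by the van der
Waals tail. We also obtain the pair distribution function inside the soft core.
\end{abstract}

\section{Introduction}\label{sec:intro}
Ultracold atoms in tight waveguides realize one-dimensional (1D) Bose gases \cite{cazalilla}, and
off-resonant coupling to a Rydberg level gives them an interaction with a flat core and a van der
Waals tail \cite{henkel,pupillo}. Teruzzi, Galli and Bertaina \cite{TGB} simulated this system at
low density. For three interaction strengths, they found agreement with the Lieb-Liniger (LL)
\cite{LL}, Tonks-Girardeau (TG) and hard-rod (HR) \cite{Girardeau} models of equal scattering
length $a$. Later simulations showed deviations from the TG gas at $a=0$ as the density $n$ grows
\cite{TAPGB}, and explored the cluster regime \cite{Rossotti,Yu}.

On the analytical side, Astrakharchik et al.\ \cite{Astra} compared the two solvable models and
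proposed that the energy per particle, in units of the TG value, always starts as
$1+2na+3(na)^2$, with non-universal terms at third order. Two-body data have also been used in
approximate theories of the speed of sound \cite{Valiente} and of finite-range effects
\cite{Cappellaro}. The best rigorous result known to us is due to Agerskov, Reuvers and Solovej
\cite{ARS} (see also \cite{LS} for fermions). They proved the term $2na$, with error $O(n^{6/5})$
for finite range, and listed the second order as an open problem. Their decay assumption excludes
an $r^{-6}$ tail.

In this paper we prove the second-order term for soft potentials, with or without such a tail,
and we determine the third and the fourth. We measure lengths in units of the core radius $R_C$
and energies in units of $\hbar^2/mR_C^2$, and consider
\begin{equation}\label{eq:H}
H=H_0+\sum_{i<j}v_L(x_i-x_j),\qquad H_0=-\frac12\sum_i\partial_i^2,
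\end{equation}
for $N$ bosons on a ring of length $L=N/n$, where $v_L(r)=\sum_{m\in\mathbb Z}v(r+mL)$. The
potential $v$ is even, bounded, nonnegative, and larger than a positive constant near the origin.
For large $r$ it is continuously differentiable, with
\begin{equation}\label{eq:tail}
v(r)=C_6r^{-6}+O(r^{-7}),\qquad v'(r)=O(r^{-7}).
\end{equation}
This includes the shoulder potential $U/(1+r^6)$ of \cite{TGB} for every $U>0$, with $C_6=U$, and
the step potential, with $C_6=0$. The ground state $\gs$ is positive and translation invariant.
Its energy $E(N,L)$ is also the lowest one in the absence of symmetry constraints.

\section{Scattering length and effective volume}\label{sec:scatt}
Let $f$ be the even solution of $f''=vf$ with $f'(+\infty)=1$. It is positive and convex. The
scattering length $a$ is defined by $f(r)=r-a+\int_r^\infty(s-r)v(s)f(s)\,ds$, so that
\begin{equation}\label{eq:f}
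f(r)=r-a+\frac{C_6}{12r^3}+O(r^{-4}),\qquad f'(r)=1-\frac{C_6}{4r^4}+O(r^{-5}).
\end{equation}
We also need the effective volume
\begin{equation}\label{eq:b}
b=\lim_{r\to\infty}\Big[\int_0^rf^2-\frac{(r-a)^3}{3}\Big].
\end{equation}
It is a form of the effective-range integral \cite{Bethe} which stays finite at $a=0$. It
vanishes for hard rods and equals $a^3/3$ for the LL interaction. For a step of unit radius and
height $\kappa^2$ one has $f=\cosh(\kappa r)/(\kappa\sinh\kappa)$ inside the core, and
\begin{equation}\label{eq:step}
a=1-\frac{\coth\kappa}{\kappa},\qquad
b=\frac1{2\kappa^2\sinh^2\kappa}+\frac{\coth\kappa}{2\kappa^3}-\frac{\coth^3\kappa}{3\kappa^3}.
\end{equation}

Our method is to transport the weight $f(y)^2dy$ onto the free-fermion weight $t^2dt$. For two
particles this takes two steps.

First, fix a large $r_1>|a|+1$. Choose an odd $C^3$ function $\tilde f$, positive for $t>0$, such
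that $\tilde f(t)=t$ near $0$, $\tilde f(t)=f(t+a)$ for $t\ge r_1-a$, and
$\int_0^{r_1-a}\tilde f^2=\int_0^{r_1}f^2$. Define $t=\tau(y)$ by
$\int_0^t\tilde f^2=\int_0^yf^2$. Then $\tau(y)=y-a$ for $y\ge r_1$, while for $0<y<r_1$
\begin{equation}\label{eq:tau}
c_0\le\tau'(y)=f(y)^2/\tilde f(t)^2\le Ct^{-2}
\end{equation}
with some $0<c_0\le1$. Notice that $b=\int_0^\infty(\tilde f^2-t^2)\,dt$.

Second, for $0\le\lambda\le1$ we set
\begin{equation}\label{eq:J}
J_\lambda^2=\lambda+(1-\lambda)\frac{\tilde f^2}{t^2},\qquad
\gamma_\lambda=\frac{J_\lambda'}{J_\lambda},\qquad
\sigma_\lambda=\frac1{t^2J_\lambda^2}\int_0^t(\tilde f(s)^2-s^2)\,ds.
\end{equation}
The flow $dt/d\lambda=\sigma_\lambda(t)$ transports the weight $t^2J_\lambda^2$, because
\begin{equation}\label{eq:cont}
\partial_\lambda\log J_\lambda+\sigma_\lambda(1/t+\gamma_\lambda)+\sigma_\lambda'/2=0.
\end{equation}
Let $\omega_\lambda=t\alpha_\lambda$ be the function that is constant along this flow, with
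$\alpha_0=\gamma_0$. We say that an odd function has \emph{order} $p$ if its $m$-th derivative is
$O((1+|t|)^{-p-m})$. By \eqref{eq:tail} and \eqref{eq:f}, $\sigma_\lambda$ has order $2$ for
$m\le3$, while $\gamma_\lambda$ and $\alpha_\lambda$ have order $5$ for $m\le2$. All three vanish
near $0$. Since the flow moves $t$ by $O(t^{-2})$, Eq.~\eqref{eq:f} gives
\begin{equation}\label{eq:omtail}
\omega_1(t)=-\frac{C_6}{3t^4}+O(t^{-5}).
\end{equation}
A change of variables and an integration by parts give
\begin{equation}\label{eq:ommom}
\int_0^\infty\omega_1t^2dt=\int_0^\infty\omega_0\tilde f^2dt
=\int_0^\infty t^3J_0J_0'\,dt=-\frac{3b}2.
\end{equation}

\section{Methods}\label{sec:methods}
We show that three particles are rarely close together, so that the above maps extend to the
many-body system. This point transformation, in the spirit of \cite{EgerGross,Moser}, leads to
weakly perturbed free fermions. We then prove that first-order perturbation theory is accurate
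for them, without using a spectral gap.

In this section $n$ is small and $Nn^6$ lies between two fixed positive constants. We set
\[
\ell=L-Na,\qquad \nu=\frac N\ell=\frac n{1-na},\qquad k_F=\pi\nu,\qquad \Lambda=\log\frac1n.
\]
Constants $C$ depend only on the bounds assumed on $v$. Those implied by $O$ and $\lesssim$ may
also depend on two parameters $R,\delta$, which will be fixed independently of $n$. An energy
$O(\ell^{-2})$ per pair adds up to $O(n^2)$, which is negligible against $Nn^7$.

On the ring of length $\ell$, we write $z_{ij}$ for $z_i-z_j$ reduced to $[-\ell/2,\ell/2]$. The
normalized ground state of the ideal Fermi gas is
$\Phi\propto\prod_{i<j}\sin[\pi(z_i-z_j)/\ell]$, antiperiodic if $N$ is even. Its energy is
$E_\Phi=\pi^2\nu^2(N-1/N)/6$, and $\partial_i\log|\Phi|=\sum_{j\ne i}c(z_{ij})$, where
\[
c(t)=(\pi/\ell)\cot(\pi t/\ell)=1/t+O(t/\ell^2).
\]
To place $\log J_\lambda$ and $\sigma_\lambda$ on the ring, we cut them off smoothly between
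$|t|=\ell/8$ and $\ell/4$, and define $\gamma_\lambda,\omega_\lambda$ accordingly. The orders and
\eqref{eq:omtail} are unchanged, and \eqref{eq:ommom} holds up to $O(1/\ell)$.

\subsection{Probability of close encounters}
Let $d_{ij}$ be one plus the distance between particles $i$ and $j$ on the ring. For a triple $T$
of particles, let $d_T$ and $D_T$ be the smallest and the largest $d_{ij}$, and put
$w_T=\min(1,nd_T)\min(1,nD_T)^2$. We normalize the $k$-body densities $\rho_k$ to $N!/(N-k)!$.

\begin{lemma}\label{lem:rho}
In the state $\gs$ one has $\rho_k\le Cn^kw_T^2$ for $k=3,4,5$, where $T$ is any triple of
arguments. The same holds for $\Phi$, even with the true distances in place of the $d_{ij}$.
\end{lemma}

\begin{proof}
(i) \emph{Chemical potential.} For Lipschitz $\Theta$ we have the identity
\begin{equation}\label{eq:IMS}
\av{\Theta\gs,(H-E)\Theta\gs}=\tfrac12\av{|\nabla\Theta|^2}_{\gs}.
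\end{equation}
Add a particle to the ground state of $N'<N$ particles with the factor $\min(1,4nr)$, where $r$
is its distance from the nearest other particle. The squared norm is at least $L/2$. By the same
identity, the added energy before normalization is at most $Cn^2L+Cn^2N\int r^2v$. Hence
$E(N'+1,L)-E(N',L)\le Cn^2$.

(ii) \emph{Supersolutions.} Let $H_k$ be the $k$-body Hamiltonian on the line. For $k=2,3$ we
construct $F_k$, comparable to $\prod_{i<j}(1+|x_i-x_j|)$, with $H_kF_k\ge0$. We take $F_2=f$.
For three particles with gaps $x\le y$, let $F=f(x)f(y)f(x+y)$. Differentiation gives
\[
\frac{H_3F^\theta}{F^\theta}=(1-\theta)\sum_{r=x,y,x+y}
\Big[v(r)+\theta\frac{f'(r)^2}{f(r)^2}\Big]-\theta^2\frac IF,
\]
\[
I=f'(x)\big[f'(x+y)f(y)-f'(y)f(x+y)\big]+f(x)f'(y)f'(x+y).
\]
By \eqref{eq:f} the two terms of $I$ are $-x+O(1)$ and $x+O(1)$, so $I$ is bounded. Also
$v+(f'/f)^2\ge C^{-1}(1+r)^{-2}$. Therefore $H_3(F+F^{3/4})\ge C^{-1}(1+y)^{1/4}-C$. Let
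$p_k(\beta)=e^{-\beta H_k}1$. The bounded function $F_0=\int_0^1p_3(\beta)\,d\beta$ satisfies
$H_3F_0=1-p_3(1)$, which is a continuous, strictly positive function of the gaps. We can thus
take $F_3=F+F^{3/4}+CF_0$.

(iii) \emph{Survival probability.} Let $m=k(k-1)/2$. Either two particles are within
$\varepsilon\sqrt\beta$ of each other, or $1\le C(\varepsilon\sqrt\beta)^{-m}F_k$. Apply
$e^{-\beta H_k}$, which is dominated by the free heat kernel and satisfies
$e^{-\beta H_k}F_k\le F_k$. For a small fixed $\varepsilon$ this gives
$p_k(\beta)\le\frac14+C\beta^{-m/2}F_k$. A second application gives
$p_k(2\beta)\le\frac14p_k(\beta)+C\beta^{-m/2}F_k$. Since $2^{m/2}<4$, iteration from
$\beta\le1$ yields $p_k(\beta)\le C\beta^{-m/2}F_k$.

(iv) \emph{Densities.} We use a form of the Schr\"odinger inequality of \cite{HO}. In the
Feynman-Kac formula for $\gs=e^{-\beta(H-E)}\gs$, drop the interaction between the first $k$
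particles and the others, and take the $L^2$ norm in the other coordinates. For $\beta=n^{-2}$,
step (i) gives $\sqrt{\rho_k}\le Ce^{-\beta H_k}\sqrt{\rho_k}$. Keeping only the interactions
within a pair or a triple, step (iii) gives
\[
\rho_k\le C\bar\rho\,w_T^2,\qquad \bar\rho=\sup\rho_k.
\]
To bound $\bar\rho$, drop all interactions. By Jensen's inequality, $\rho_k$ is at most $C$ times
its Gaussian average on the scale $1/n$. Cover the ring by intervals of length $\varepsilon/n$,
and let $M$ be the number of particles in one of them. The inequalities of H\"older and
Minkowski, with translation invariance, give $\bar\rho\le C(n/\varepsilon)^k\av{M^k}$. Now
$M^k\le C[1+M(M-1)\cdots(M-k+1)]$, and $w_T\le2\varepsilon$ within an interval if
$n\le\varepsilon$. Thus $\bar\rho\le C(n/\varepsilon)^k+C\varepsilon^2\bar\rho$, and a small
fixed $\varepsilon$ gives $\bar\rho\le Cn^k$.

For $\Phi$, $\rho_k$ is the Gram determinant of the vectors $(\ell^{-1/2}e^{iqz_j})_{|q|<k_F}$,
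whose $m$-th derivatives have squared norm $O(n^{1+2m})$. Take divided differences within a pair
or a triple and use Hadamard's inequality. \qed
\end{proof}

Our many-body errors will be bounded by the single function
\begin{equation}\label{eq:R}
\cR=\sum_iY_i^2+\sum_T\Big[D_T^{-7}+d_T^{-4}D_T^{-3}\!\!\sum_{i\in T,\,l\notin T}\!\!d_{il}^{-2}\Big],
\qquad Y_i=\sum_{T\ni i}d_T^{-2}D_T^{-2}.
\end{equation}
The product of any two $d_{ij}$ in a triple is at least $d_TD_T/2$. Hence
\begin{equation}\label{eq:U}
d_{ij}^{-2}U_{ij}\le CY_i,\qquad\text{where}\quad U_{ij}=\sum_{k\ne i,j}(d_{ik}^{-2}+d_{jk}^{-2}).
\end{equation}

\begin{lemma}\label{lem:R}
In both $\gs$ and $\Phi$ one has $\av\cR\le CNn^7$, and the mean number of triples with
$D_T=O(1)$ is $O(Nn^8)$.
\end{lemma}

\begin{proof}
The last claim is immediate from Lemma~\ref{lem:rho}. For $x\ge1$ let $p(x)=\min(1,nx)/x^2$ and
$q(x)=\min(n^2,x^{-2})$. The integrals of $p,p^2,q,q^2$ are $O(n\Lambda)$, $O(n^2)$, $O(n)$,
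$O(n^3)$. For $T=\{1,2,3\}$ it follows that
\[
\mu(d_{12}):=n\int p(d_T)q(D_T)\,dx_3\le Cn^2[p(d_{12})+\Lambda q(d_{12})].
\]
Expand $Y_i^2$ over two triples $T,T'$ and use $\rho_k\le Cn^kw_Tw_{T'}$. Triples sharing three,
two or one particles contribute per particle at most a constant times
\[
n^2\int p^2\int q^2\le Cn^7,\qquad n\int\mu^2\le Cn^7,\qquad
\Big(n\int\mu\Big)^2\le Cn^8\Lambda^2.
\]
The term $D_T^{-7}$ gives $Cn^2\int_1^\infty x^{-6}\min(1,nx)^6dx\le Cn^7$. In the last term the
sum over $l$ gives a factor $Cn$, and the triple gives
\[
Cn^2\int_1^\infty\frac{\min(1,nx)^2}{x^4}\,dx\int_1^\infty\frac{\min(1,nx)^4}{x^3}\,dx\le Cn^6.
\]
\qed
\end{proof}

\subsection{Mapping to fermions}
Call a configuration \emph{sparse} if every arc containing three particles has length at least
$R$, where $R\gg r_1$. Call a pair \emph{close} if its distance $y$ is less than $r_1$. In a
sparse configuration, close pairs are disjoint and far from all other particles.

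Order the particles and put $z_i=x_i-ia$, as for hard rods. Then move the members of each close
pair, at fixed midpoint, so that $z_{i+1}-z_i=\tau(y)$. Modulo common translations, this is an
injective map to configurations on the ring $\ell$. It commutes with cyclic relabeling and has
Jacobian $\prod_{\rm close}\tau'$. We follow it by the flow $Z_\lambda$ of
\begin{equation}\label{eq:flow}
\frac{dz_i}{d\lambda}=X_i=\frac12\sum_{j\ne i}\sigma_\lambda(z_{ij}).
\end{equation}
As long as each unit interval holds at most two particles, $|X_i|\le C$, and the matrix
$\nabla X$ has norm at most $C$ on both $l^1$ and $l^2$. An arc made of $m\ge2$ gaps has initial
length at least $Rm/3$, and its length changes by at most $Cm$. For large $R$, therefore, three
particles span at least $R/2$ at every stage. Moreover, all $d_{ij}$, and hence $\cR$, change by
bounded factors, and $\nabla Z_\lambda$ and its inverse have norm at most $C$.

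For odd functions we define the three-body sum
\[
\{\alpha,\tilde\alpha\}=\sum_{i,j,k\ \rm distinct}\alpha(z_{ij})\,\tilde\alpha(z_{ik}).
\]
Let $\alpha$ have order $p$, and let $(1,2)$ be the closest pair of $T=\{1,2,3\}$, with
$t=z_{12}$ and midpoint $\bar z$. The contribution of $T$ to $\{\alpha,c\}$ is
\begin{equation}\label{eq:triple}
t\alpha(t)\,Q+Q_\alpha,\qquad Q=\int_{-1/2}^{1/2}c'(\bar z-z_3+ut)\,du,
\end{equation}
\[
Q_\alpha=tc(t)\int_{-1/2}^{1/2}\alpha'(\bar z-z_3+ut)\,du
+\alpha(z_{13})c(z_{23})+\alpha(z_{23})c(z_{13}).
\]
The $m$-th derivatives of $Q$ are $O(D_T^{-2-m})$. Those of $Q_\alpha$ involve $m+1$ derivatives
of $\alpha$ and are $O(D_T^{-p-1-m})$. Since $Q$ is even in $t$, we also have
$\partial_tQ=O(d_TD_T^{-4})$. Here and below, for a pair $(i,j)$, $t=z_{ij}$ and
$\partial_t=(\partial_i-\partial_j)/2$.

Let $\Phi_\lambda=\Phi\prod_{i<j}J_\lambda(z_{ij})$, so that $\Phi_1=\Phi$. Differentiating in
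$\lambda$ shows that
\begin{equation}\label{eq:G}
\Phi(Z_1z)^2\det\nabla Z_1=e^{2\cG(z)}\Phi_0(z)^2,\qquad
\cG=\int_0^1G_\lambda\circ Z_\lambda\,d\lambda,
\end{equation}
where $G_\lambda=(\partial_\lambda+X\cdot\nabla)\log|\Phi_\lambda|+\frac12\nabla\cdot X$. The
three-body part of $G_\lambda$ is $\frac12\{\sigma_\lambda,c+\gamma_\lambda\}$. By
\eqref{eq:triple}, and directly for $\gamma_\lambda$, each triple contributes
$O(d_T^{-2}D_T^{-2})$ to its first and second derivatives. The two-body part cancels by
\eqref{eq:cont}, up to terms due to the cutoff and to $c-1/t$. Their first and second derivatives
are $O(\ell^{-2}d_{ij}^{-2})$, which is dominated by the bound for any triple containing $i,j$.
Hence
\begin{equation}\label{eq:dG}
|\partial_iG_\lambda|+|\partial_i\partial_jG_\lambda|\le CY_i,\qquad|\nabla\cG|^2\le C\cR.
\end{equation}

Now let $\Psi\ge0$ be a normalized, translation invariant bosonic state of finite energy,
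supported on sparse configurations. We transport the probability density $\Psi^2$ and write its
image at stage $\lambda$ as $\chi_\lambda^2$, where $\chi_\lambda=\phi_\lambda\Phi_\lambda$ and
$\phi_\lambda\ge0$ is symmetric. We call $\Psi$ \emph{admissible} if $\phi_0$ is Lipschitz and
$\av\cR_\Psi\lesssim Nn^7$. Define
\[
\cD_\lambda=\frac12\int|\nabla\phi_\lambda|^2\Phi_\lambda^2,\qquad
W_\lambda=-\{\alpha_\lambda,c\},
\]
\[
\cC=\int\sum_{\rm close}(\tau'^2-1)(\partial_t\phi_0+B_0\phi_0)^2\Phi_0^2,
\]
where $B_0=\partial_t\log|\Phi_0|-\tilde f'/\tilde f$. For a close pair, the mean value theorem
gives $|B_0|\le C|t|U_{ij}$.

\begin{lemma}\label{lem:map}
For admissible $\Psi$ one has $\cD_1\le C\cD_0+O(Nn^7)$ and
\begin{equation}\label{eq:map}
\av H_\Psi=E_\Phi+\cD_0+\cC+\av{W_1}_{\chi_1}+O(Nn^7).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:G}, $\phi_1\circ Z_1=\phi_0e^{-\cG}$. The first claim follows from \eqref{eq:dG}.

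For functions of one variable related by $\Psi(y)/f(y)=\chi(t)/\tilde f(t)$, integration by parts
gives
\[
\int_0^{r_1}(\Psi'^2+v\Psi^2)\,dy=\int_0^{r_1-a}\Big[\chi'^2+\frac{\tilde f''}{\tilde f}\chi^2
+(\tau'^2-1)\Big(\chi'-\frac{\tilde f'}{\tilde f}\chi\Big)^2\Big]dt,
\]
since the boundary terms on the two sides agree. We apply this to each close pair, at fixed
midpoint and other coordinates. The rest of the kinetic energy is unchanged by the first map.

For any other pair we replace $v_L$ by $v(|z_{ij}|+a)=(\tilde f''/\tilde f)(z_{ij})$. Periodic
images and pairs with $|z_{ij}|>\ell/8$ cost $O(\ell^{-6})$ each. If $m\ge1$ particles lie
between $i$ and $j$, the error is $O(md_{ij}^{-7})$ by \eqref{eq:tail}. If none does, the error
vanishes unless $i$ or $j$ has a close partner, and then it is $O(d_{ij}^{-7})$. These errors add
up to at most $C\sum_TD_T^{-7}\le C\cR$.

Next, since $\tilde f''/\tilde f=\gamma_0'+\gamma_0^2+2\gamma_0c+O(\ell^{-2})$, we have
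\[
\Big[H_0+\sum_{i<j}\frac{\tilde f''}{\tilde f}(z_{ij})\Big]\Phi_0
=\Big[E_\Phi+W_0-\frac12\{\gamma_0,\gamma_0\}+O(n^2)\Big]\Phi_0,
\]
and $|\{\gamma_0,\gamma_0\}|\le C\sum_Td_T^{-5}D_T^{-5}\le C\cR$. An integration by parts now
proves \eqref{eq:map} with $\av{W_0}_{\chi_0}$ in place of $\av{W_1}_{\chi_1}$.

It remains to differentiate \eqref{eq:triple}, for $\alpha=\alpha_\lambda$, along the flow. One
has $dt/d\lambda=\sigma_\lambda(t)+O(U_{12})$, and therefore
$d\omega_\lambda(t)/d\lambda=O(d_T^{-5}U_{12})$. The velocities of $\bar z$ and $z_3$ are
$O(U_{12})$ and $O(\sum_{l\ne3}d_{3l}^{-2})$. Finally, $\partial_\lambda\alpha_\lambda$ has order
$8$ for $m\le1$. Using $\partial_tQ=O(d_TD_T^{-4})$ and $U_{12}\ge D_T^{-2}$, the derivative of
\eqref{eq:triple} is at most
\[
C\Big[d_T^{-4}D_T^{-2}U_{12}+d_T^{-4}D_T^{-3}\sum_{l\notin T}d_{3l}^{-2}+D_T^{-7}\Big].
\]
By \eqref{eq:U}, the sum over $T$ is at most $C\cR$. Thus $|W_1\circ Z_1-W_0|\le C\cR$. \qed
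\end{proof}

\subsection{Stability of the Fermi sea}
\begin{lemma}\label{lem:stab}
Given $\delta>0$, if $R$ is large enough, every admissible $\Psi$ satisfies
\[
|\av{W_1}_{\chi_1}-\av{W_1}_\Phi|\le\delta\cD_1+O(Nn^7\Lambda^2).
\]
\end{lemma}

\begin{proof}
We drop the index $1$. Notice that $\cD=\av{H_0}_\chi-E_\Phi$. It suffices to obtain the
coefficient $C(\delta+R^{-2})$ in front of $\cD$.

(i) \emph{Reduction to a two-body operator.} Let $g(t)=-\int_{|t|}^\infty\alpha$. Then
\begin{equation}\label{eq:g}
(H_0-E_\Phi)\sum_{i<j}g(z_{ij})\,\Phi=\Big[W-\sum_{i<j}(\alpha'+2\alpha c)(z_{ij})\Big]\Phi.
\end{equation}
The function $s(t)=2t^{-2}\int_0^tu^2g(u)\,du$ is linear near $0$, has order $2$ for $m\le4$, and
solves $s/t+s'/2=g$. We cut it off like $\sigma_\lambda$. With $S=\sum_{i<j}(s\partial_t+s'/2)$
and $A=\partial_t-c(t)$ we find
\begin{align*}
[H_0,S]&=-\sum_{i<j}(2\partial_ts'\partial_t+s'''/2)\\
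&=\sum_{i<j}\big[2A^\dagger s'A-\alpha'-2\alpha c+O(\ell^{-2})\big].
\end{align*}
Moreover $S\Phi=(\sum_{i<j}g+P)\Phi$, where $P$ equals $\frac12\{s,c\}$ up to small pair terms.
As in \eqref{eq:dG}, $|\partial_iP|\le CY_i$ on the support of $\chi$. Take the scalar product of
$(H_0-E_\Phi)S\Phi=[H_0,S]\Phi$ with $\phi^2\Phi$ and use \eqref{eq:g}. The result is
\begin{equation}\label{eq:conv}
\av W_\chi=2\sum_{i<j}\int s'\big(|A\chi|^2-|\partial_t\phi|^2\Phi^2\big)
-\int\phi\nabla\phi\cdot\nabla P\,\Phi^2+O(n^2).
\end{equation}
By the Cauchy-Schwarz inequality, the last integral is at most $\delta\cD+O(Nn^7)$ in modulus.

Pairs with $|t|\le R/8$ are disjoint. For them, $B=A\Phi/\Phi$ satisfies
$|B|\lesssim U_{ij}\lesssim Y_i$, and the bracket in \eqref{eq:conv} equals
$(2B\phi\,\partial_t\phi+B^2\phi^2)\Phi^2$. So they too contribute at most $\delta\cD+O(Nn^7)$.
For the other pairs, the terms $s'|\partial_t\phi|^2$ contribute at most $CR^{-2}\cD$. What is
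left is
\[
K[\chi]=2\sum_{i<j}\int h(z_{ij})|A\chi|^2,\qquad h=s'\,\mathbf 1_{|t|>R/8}.
\]

(ii) \emph{High momenta.} In terms of fermionic field operators,
\[
K[\chi]=\iint h(x-y)\|A\psi_x\psi_y\chi\|^2dx\,dy.
\]
Split $\psi=\psi^<+\psi^>$, where $\psi^<$ contains the momenta $|k|\le2k_F$. The $m$-th
derivative of $\psi^<_x$ is a bounded operator of squared norm $O(n^{1+2m})$. At fixed midpoint,
$\psi^<_x\psi^<_y$ is odd in $t=x-y$, and $\partial_t-1/t$ annihilates its linear part. Taylor's
formula gives
\begin{equation}\label{eq:low}
\|A\psi^<_x\psi^<_y\|\le Cn^2\min(1,n|t|)^2.
\end{equation}
In particular, pairs with $|t|\le R/8$ contribute $O(Nn^7)$ to \eqref{eq:conv} when $\phi=1$.
Hence $\av W_\Phi=K[\Phi]+O(Nn^7)$.

Let $N_k$ be the mean number of particles in the mode $k$ if $|k|>k_F$, and of holes otherwise.
Then
\begin{equation}\label{eq:Dk}
\cD=\tfrac12\sum_k|k^2-k_F^2|N_k,\qquad
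\int\big(\|\partial_x\psi^>_x\chi\|^2+n^2\|\psi^>_x\chi\|^2\big)dx\le C\cD.
\end{equation}
Put $\Xi=(\psi_x\psi_y-\psi^<_x\psi^<_y)\chi=(\psi^>_x\psi_y+\psi^<_x\psi^>_y)\chi$. We claim
that, for any nonincreasing function $\kappa\ge0$ of $|t|$,
\begin{equation}\label{eq:high}
\iint\kappa\|A\Xi\|^2\le C\iint\kappa\|\partial_x\Xi\|^2
\le C\Big[\kappa(0)+\int_0^{\ell/2}\kappa\Big]\cD.
\end{equation}
The first inequality follows from the antisymmetry of $\Xi$ and Hardy's inequality on each
interval $|t|<t_0$. For the second, consider first $\psi_y\partial_x\psi^>_x\chi$. The vector
$\partial_x\psi^>_x\chi$ is supported on configurations with at most two particles per unit
interval. There $\int\kappa\,\psi_y^\dagger\psi_y\,dy\le C[\kappa(0)+\int\kappa]$, and
\eqref{eq:Dk} applies. For the other term use $\|\partial_x\psi^<_x\|^2\le Cn^3$ and
\eqref{eq:Dk}.

Let $K^<$ be $K$ with $\psi^<$ in place of $\psi$, so that $K^<[\Phi]=K[\Phi]$. In
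$K[\chi]-K^<[\chi]$, the term quadratic in $\Xi$ is at most $CR^{-2}\cD$, by \eqref{eq:high} with
$\kappa=(R+|t|)^{-3}$. For the cross term we use the Cauchy-Schwarz inequality with
$\kappa=(1+|t|)^{-1}$, together with \eqref{eq:low}. It is at most
\[
C(\Lambda\cD)^{1/2}\Big[\ell n^4\int_1^\infty\frac{\min(1,nt)^4}{t^5}\,dt\Big]^{1/2}
\le\delta\cD+O(Nn^7\Lambda^2).
\]

(iii) \emph{Low momenta.} Let $\eta=\cD/(Nn^2)$. We claim that the expectations of
$\psi^{<\dagger}_{x_1}\psi^{<\dagger}_{x_2}\psi^<_{x_3}\psi^<_{x_4}$ in $\chi$ and in $\Phi$
differ by at most $Cn^2\sqrt\eta$.

At most $C\varepsilon N$ modes lie within $\varepsilon n$ of the Fermi points. By \eqref{eq:Dk},
the other modes carry at most $CN\eta/\varepsilon$ excitations. Hence
$\sum_kN_k\le CN\sqrt\eta$, as in \cite{LSS}. Split each field into a particle annihilator and a
hole creator, both of norm $O(\sqrt n)$. By translation invariance, a particle or hole
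annihilator maps $\chi$ to a vector of squared norm $O(n\sqrt\eta)$.

Now apply Wick's theorem. The fully contracted terms give the expectation in $\Phi$. Each
normal-ordered term containing both a creator and an annihilator is $O(n^2\sqrt\eta)$. Quadratic
terms which create or destroy a particle-hole pair vanish, because $\chi$ has definite momentum.
There remain products of four annihilators, and their adjoints. Decompose each annihilator into
shells at distance between $\varepsilon n$ and $2\varepsilon n$ from the Fermi points, with
$\varepsilon=2,1,\frac12,\dots$ Group the terms according to the outermost shell and the first
factor that lies in it, and anticommute this factor to the right. It maps $\chi$ to a vector of
squared norm $O(n\eta/\varepsilon)$. The other three factors, each summed over its allowed
shells, have squared norm $O(\varepsilon n)$. The total is at most
$C\sum_\varepsilon(\varepsilon n)^{3/2}(n\eta/\varepsilon)^{1/2}\le Cn^2\sqrt\eta$, as claimed.

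Take $(x_1,\dots,x_4)=(-t,t,t',-t')/2$. The difference of the two expectations is odd in $t$ and
in $t'$, and contains only wave vectors up to $2k_F$. By Bernstein's inequality, each derivative
costs a factor $Cn$. Arguing as for \eqref{eq:low} in both variables, we obtain
\[
|K^<[\chi]-K^<[\Phi]|\le C\ell n^4\sqrt\eta\int|h|\min(1,n|t|)^4dt\le CNn^5\sqrt\eta.
\]
This is at most $\delta\cD+O(Nn^8)$. \qed
\end{proof}

\section{Results}\label{sec:results}
\begin{theorem}\label{thm}
Let $v$ be as in Sec.~\ref{sec:intro}, let $\nu=n/(1-na)$, and define
\begin{equation}\label{eq:main}
e(n)=\frac{\pi^2}{6}\nu^2-\frac{2\pi^4}{15}b\,\nu^5+\frac{2\pi^6}{315}C_6\,\nu^6.
\end{equation}
There are $n_0,C>0$ such that, for $n=N/L\le n_0$ and all $N\ge n^{-6}$,
\begin{equation}\label{eq:bound}
\big|E(N,L)/N-e(n)\big|\le Cn^7\log^2n.
\end{equation}
In particular, in the thermodynamic limit,
\begin{multline}\label{eq:series}
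\frac EN=\frac{\pi^2n^2}{6}\Big[1+2an+3a^2n^2+\Big(4a^3-\frac{4\pi^2}5b\Big)n^3\\
+\Big(5a^4-4\pi^2ab+\frac{4\pi^4}{105}C_6\Big)n^4+O(n^5\log^2n)\Big].
\end{multline}
\end{theorem}

\begin{proof}
In steps (i)--(iii), $N$ is of order $n^{-6}$, as in Sec.~\ref{sec:methods}.

(i) \emph{The coefficients.} The scalar product of \eqref{eq:g} with $\Phi$ shows that
$\av{W_1}_\Phi=\av{\sum_{i<j}(\alpha_1'+2\alpha_1c)}_\Phi$. In this state
$\rho_2=\nu^2g_F(k_Ft)+O(\ell^{-2})$, with
\[
g_F(u)=1-\frac{\sin^2u}{u^2}=\frac{u^2}3-\frac{2u^4}{45}+\hat g(u).
\]
Put $\xi(u)=u(\hat g/u^2)'$, which is $O(\min(u^4,u^2))$. An integration by parts gives
\[
\frac{\av{W_1}_\Phi}N=\nu k_F^2\int_0^\infty\omega_1(t)
\Big[\frac4{45}k_F^2t^2-\xi(k_Ft)\Big]dt+O(n^7).
\]
We use \eqref{eq:ommom} in the first term and \eqref{eq:omtail} in the second, and integrate by
parts again:
\[
\frac{\av{W_1}_\Phi}N=-\frac2{15}b\nu k_F^4
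+C_6\nu k_F^5\int_0^\infty\frac{\hat g(u)}{u^6}\,du+O(n^7\Lambda).
\]
The function $u^2\hat g$ is the remainder of $\frac12\cos2u$ after its Taylor polynomial of
degree six. Seven integrations by parts reduce the last integral to
$(64/7!)\int_0^\infty u^{-1}\sin2u\,du=2\pi/315$. Therefore
$E_\Phi+\av{W_1}_\Phi=Ne(n)+O(Nn^7\Lambda)$.

The constant $C$ in Lemma~\ref{lem:map} does not depend on $R$. We can thus fix $\delta$, and
then $R$, so that Lemmas~\ref{lem:map} and \ref{lem:stab} give, for all admissible $\Psi$,
\begin{equation}\label{eq:two}
\big|\av H_\Psi-Ne(n)-\cD_0-\cC\big|\le\tfrac12c_0^2\,\cD_0+O(Nn^7\Lambda^2).
\end{equation}

(ii) \emph{Lower bound.} For ordered particles let $\Theta=\prod_i\theta(x_{i+2}-x_i)$, where
$\theta$ rises linearly from $0$ at $R$ to $1$ at $R+1$. Both $1-\Theta^2$ and $|\nabla\Theta|^2$
are bounded by a constant times the number of triples spanning at most $R+1$. Take
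$\Psi\propto\Theta\gs$. By Lemma~\ref{lem:R} and $Nn^8\ll1$, we have $\Psi^2\le2\gs^2$, and
\eqref{eq:IMS} gives $\av H_\Psi\le E(N,L)+O(Nn^8)$. The function $\phi_0$ is Lipschitz, because
$\Theta\gs$ and $\tau^{-1}$ are, and because $\sqrt{\tau'}\tilde f=f>0$. So $\Psi$ is admissible.

Close pairs are disjoint, so $\int\sum_{\rm close}|\partial_t\phi_0|^2\Phi_0^2\le\cD_0$. Using
\eqref{eq:tau} and $|B_0|\le CY_i$, we get $\cC\ge-(1-c_0^2/2)\cD_0-O(Nn^7)$. Then \eqref{eq:two}
yields $E(N,L)\ge Ne(n)-O(Nn^7\Lambda^2)$.

(iii) \emph{Upper bound.} Choose $\Psi$ such that $\phi_0\propto\Theta e^{\cG}$, with $\Theta$
evaluated at the original configuration. By \eqref{eq:G}, $\chi_1\propto\Theta\Phi$. If all
triples of a final configuration span at least $4R$, reversing the two maps shows that it is the
image of a configuration with $\Theta=1$. Hence $\chi_1^2\le2\Phi^2$ by Lemma~\ref{lem:R}. It
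follows that $\av\cR_\Psi\lesssim Nn^7$ and, by \eqref{eq:dG}, that $\cD_0\lesssim Nn^7$.

Since $\tau'$ is unbounded, to estimate $\cC$ we need the following bound for a close pair
$(i,j)$:
\begin{equation}\label{eq:dt}
|\partial_t\cG|\le C|t|U_{ij}.
\end{equation}
To prove it, note that $|t|$ changes by a bounded factor along the flow. Also $Y_k\le C$ for all
$k$, and $Y_i+Y_j\le CU_{ij}$, as one sees by fixing the particle of each triple that is farthest
from $i$ (or $j$) and summing over the remaining one. Let $\mathbf u$ be the constant vector with
$\mathbf u\cdot\nabla=\partial_t$. By \eqref{eq:flow} and the mean value theorem,
$(\nabla X)\mathbf u$ is a bounded multiple of $\mathbf u$ plus a vector of $l^1$ norm at most
$C|t|U_{ij}$. By Duhamel's formula the same is true of $\partial_tZ_\lambda$. The second vector
contributes at most $C|t|U_{ij}$ to $\partial_t\cG$, because $|\partial_kG_\lambda|\le C$. So
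does the multiple of $\mathbf u$, because $G_\lambda$ is even in $t$ and
$|\partial_t^2G_\lambda|\le CU_{ij}$ by \eqref{eq:dG}. This proves \eqref{eq:dt}.

The term $\tau'\partial_t\Theta=\partial_y\Theta$ contributes $O(Nn^8)$ to $\cC$. By
\eqref{eq:tau} and \eqref{eq:dt}, the rest is at most $C\av{\sum t^{-2}U_{ij}^2}_\Phi$, summed
over pairs with $|t|\le C$. Lemma~\ref{lem:rho} for $\Phi$ supplies a factor $n^2t^2$. With $q$
as in Lemma~\ref{lem:R}, the expectation is at most
$CN[n^4\int q^2+n^5(\int q)^2]\le CNn^7$. Thus $\Psi$ has finite energy and is admissible, and
\eqref{eq:two} gives $E(N,L)\le Ne(n)+O(Nn^7\Lambda^2)$.

(iv) \emph{Arbitrary $N$.} Divide the ring into cells of lengths $L_j=N_j/n$, with integers
$n^{-6}\le N_j\le3n^{-6}$. An error $O(n)$ per cell is acceptable. Let
$\theta_1=\sin[\frac\pi2\min(1,r)]$ and $\theta_2=\cos[\frac\pi2\min(1,r)]$, where $r$ is the
distance from the cell boundaries.

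For the upper bound, multiply the ground state of each ring $(N_j,L_j)$ by
$\prod_i\theta_1(x_i)$. Its squared norm is at least $1-2n$, and by \eqref{eq:IMS} its energy
rises by $O(n)$. Place these states in the cells. Their densities are at most $2n$, so the
interaction between cells is $O(n^2)$ per cell.

For the lower bound, apply the IMS localization formula \cite{CFKS} to $\gs$, with
$\theta_1^2+\theta_2^2=1$ for each particle. This costs $O(n)$ per cell. Discard the energy of
the particles localized by $\theta_2$, and the interaction between cells. Adding the periodic
images within each cell costs $O(n^2)$, because $\rho_2\le Cn^2$; the proof of this bound in
Lemma~\ref{lem:rho} works for $k=2$ and needs no upper limit on $N$. Cell $j$ then contributes at
least the mean of $E(N',L_j)$, where $N'$ is random with mean $N_j-O(n)$. It suffices to show
that, for all $N'$,
\[
E(N',L_j)\ge N_je(n)+[ne(n)]'\,(N'-N_j)-O(N_jn^7\Lambda^2).
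\]
For $N_j/2\le N'\le4N_j$ this follows from step (ii), since $ne(n)$ is convex for small $n$. For
$N'<N_j/2$ the right side is negative. For $N'>4N_j$, split the particles into groups of size
between $2N_j$ and $4N_j$, and drop the interaction between groups. This gives
$E(N',L_j)\ge(4-o(1))N'e(n)$, while the right side is at most $(3+o(1))N'e(n)$. \qed
\end{proof}

The energy also determines the pair distribution function $g_2=\rho_2/n^2$ at short distances.

\begin{corollary}\label{cor}
Suppose in addition that $v$ is bounded below by a positive constant on $[0,r_0]$. For the
shoulder potential any $r_0$ is allowed. Then, for $N\ge n^{-6}$,
\begin{equation}\label{eq:g2}
\int_0^{r_0}\Big|g_2(r)-\frac{\pi^2n^2f(r)^2}{3(1-na)^3}\Big|\,dr=O(n^4|\log n|).
\end{equation}
\end{corollary}

\begin{proof}
Let $V$ be even and supported in $[-r_0,r_0]$, with $|V|\le1$. For small $|\eta|$ the potentials
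$v+\eta V$ satisfy our assumptions uniformly, and so \eqref{eq:bound} holds uniformly. Their
parameters $a,b$ are smooth in $\eta$, with uniformly bounded derivatives. The Wronskian identity
gives $\partial_\eta a=\int_0^{r_0}Vf^2$ at $\eta=0$. Hence
$\partial_\eta e=\frac{\pi^2}3\nu^3\int_0^{r_0}Vf^2+O(n^5)$ there, and
$\partial_\eta^2e=O(n^3)$. On the other hand $E/N$ is concave in $\eta$, with derivative
$n\int_0^{r_0}Vg_2$ at $0$. This derivative lies between the two one-sided difference quotients.
It therefore differs from $\partial_\eta e$ by $O(n^3|\eta|+n^7\Lambda^2/|\eta|)$. Take
$|\eta|=n^2\Lambda$ and the supremum over $V$. \qed
\end{proof}

We now compare with known results. For hard rods $b=C_6=0$, and \eqref{eq:main} is the exact
energy \cite{Girardeau}. For the LL gas with coupling $\gamma$, inserting $na=-2/\gamma$ and
$b=a^3/3$ turns the bracket in \eqref{eq:series} into
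\[
1-\frac4\gamma+\frac{12}{\gamma^2}-\frac{32}{\gamma^3}\Big(1-\frac{\pi^2}{15}\Big)
+\frac{80}{\gamma^4}\Big(1-\frac{4\pi^2}{15}\Big),
\]
which is the known strong-coupling series \cite{Lang}. These two singular interactions lie
outside our assumptions, and serve as independent checks of the coefficients. Equation
\eqref{eq:main} is also what the asymptotic Bethe ansatz \cite{Sutherland} formally gives for the
phase shift $-ak+bk^3-\pi C_6k^4/15$. That ansatz presupposes integrability, which our proof does
not use.

For the shoulder potential, Theorem~\ref{thm} accounts for the agreement with the TG and HR
energies found in \cite{TGB}: in the thermodynamic limit the relative deviation starts only with
$-4\pi^2bn^3/5$. At the TG point $a=0$, located at $U\simeq1.0903$ in \cite{TGB}, we get
\begin{equation}\label{eq:TG}
\frac EN=\frac{\pi^2n^2}6\Big[1-\frac{4\pi^2}5bn^3+\frac{4\pi^4}{105}Un^4+O(n^5\log^2n)\Big].
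\end{equation}
Here $b=\int_0^\infty(f^2-r^2)\,dr>0$, because $f$ lies above its asymptote. The energy of the
dilute soft gas is thus strictly below the TG value, in line with the trend simulated in
\cite{TAPGB}. For the step potential, $a=0$ means $\coth\kappa=\kappa$, and \eqref{eq:step} gives
exactly $b=1/6$. The relative correction is then $-2\pi^2n^3/15+O(n^5\log^2n)$.

Finally, Eq.~\eqref{eq:g2} describes the short-distance excess of $g_2$ over the TG curve noticed
in \cite{TGB}. At $a=0$ this excess is $\pi^2n^2(f^2-r^2)/3$ to leading order. For $a\ne0$ the
prefactor contains $(1-na)^{-3}$, which refines the factor $(1-na)^{-2}$ used there in the
comparison with hard rods.

\section{Conclusions}\label{sec:concl}
We have proved the low-density equation of state of 1D soft bosons through fourth order. For
bounded potentials with a repulsive core, this answers the question on the second order raised in
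\cite{ARS}, and it identifies the first two corrections to the hard-rod description of
\cite{TGB}. They depend only on the two-body quantities $a$, $b$ and $C_6$. The result concerns
$n\to0$ at fixed potential, so it does not cover the weakly coupled regime $n|a|\gg1$. We have
not estimated $n_0$, nor treated the dynamical structure factor. A natural next step is to reach
the order at which a three-body parameter, analogous to the fermionic scattering hypervolume
\cite{WangTan}, is expected to enter.

\end{document}
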